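\documentclass[11pt,a4paper]{amsart}
\usepackage[text={145mm,215mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathrm{E}}
\newcommand{\esd}{\mathrm{ESD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\io}{\iota}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{Rank}
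\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Limiting spectra of stationary Gaussian matrices]{The Lebesgue decomposition of the limiting spectrum of stationary Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the symmetric matrix built from a stationary Gaussian process on $\Z^2$, with no assumption on its spectral measure. Every limit point of the empirical spectral distribution is shown to be an atom at zero plus an absolutely continuous measure. The atom is the same for all limit points and is given by a K\"onig--Hall formula in the null sets of the spectral measure. Absolute continuity away from zero is proved for all Gaussian series $\sum_kg_kA_k$ of $N\times N$ matrices whose squared trace norms sum to $O(N)$, and this order is sharp. For complex Hermitian Gaussian matrices with independent centered entries of arbitrary variances, the mean eigenvalue density is shown to be at most $3/|x|$, in every dimension and on every scale.
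\end{abstract}

\maketitle

\section{Introduction}

One way to separate short from long range dependence is to choose a functional of a stationary process and ask when it stops behaving as in the i.i.d.\ case; see \citet{Sam}. \citet{CHS} proposed to use the eigenvalues of a matrix filled with the process. Let $\{X_{j,k}:j,k\in\Z\}$ be a real, centered, stationary Gaussian process, and put
\[
 W_N(i,j):=X_{i,j}+X_{j,i},\qquad 1\le i,j\le N.
\]
For an $N\times N$ Hermitian matrix $A$, let $\esd(A):=N^{-1}\sum_j\delta_{\lambda_j(A)}$ be its empirical spectral distribution. Assuming that the spectral measure of the process has no singular continuous part, they proved that $\esd(W_N/\sqrt N)$ converges to a law $\mu_f$ which depends only on the density $f$ of the absolutely continuous part. They left open the role of the singular continuous part.

That part is present in several basic models, among them random Toeplitz matrices, random Hankel matrices and samples of a random plane wave. No equation for the Stieltjes transform is known for the Toeplitz and Hankel limits, and the existence of a density has been treated as a separate problem for each model. In this paper we find the Lebesgue decomposition of every limit law, for every stationary Gaussian process. A singular continuous spectral measure never produces singular continuous spectrum, nor an atom away from zero. It can change the atom at zero, and we compute that atom exactly.

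The results are stated in Section \ref{sec:results}. Subsection \ref{ss:esd} contains the main one, Theorem \ref{t1}. Subsection \ref{ss:general} contains two results which do not need stationarity: a sharp criterion for absolute continuity, Theorem \ref{t2}, and a bound on the density at finite $N$, Theorem \ref{t3}. Subsection \ref{ss:lrd} returns to long range dependence. Section \ref{sec:examples} gives a corollary and examples, and Section \ref{sec:proofs} gives the proofs.

Let us describe what was known. \citet{CH} proved that $\mu_f$ is absolutely continuous when $f(x,y)+f(y,x)$ is bounded away from zero. \citet{PP} characterized $\mu_f$ by a quadratic vector equation. The $L^2$ estimate of \citet{AEK} for such equations bounds the density away from zero, so for $\mu_f$ the new part of Theorem \ref{t1} is the value of the atom. For variance profiles with finitely many blocks, the behavior at zero was determined by \citet{KR}. \citet{BDJ} constructed the Toeplitz and Hankel limits and conjectured that they have densities. \citet{SV} proved that the Toeplitz limit has a bounded density, while the Hankel case is recorded as open by \citet{BV}.

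Bounds on the mean density at all scales go back to \citet{Weg}. They are known for Wigner matrices with regular entries \citep{ESY,MS}, and for matrices with an independent GOE or GUE summand \citep{APSSS}. For random hopping operators, as in \citet{KN}, one dilates the random variables, and the constant then grows with their number per row. Theorem \ref{t3} has an absolute constant and no condition on the variances.

Several ideas in the proofs come from earlier work. The dilation just mentioned, and its combination with spectral shift bounds, are due to \citet{Klo} and \citet{HK}. The part of the matrix which this method cannot reach is handled by the intrinsic freeness theorem of \citet{BBH}. The computation of the atom is modelled on the theory of singular spaces of matrices of \citet{Fla} and \citet{Lov}. The identity behind Theorem \ref{t3} is an algebraic form of the commute time identity of \citet{CRRST}.

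\section{The results}\label{sec:results}

Let $\T:=\R/2\pi\Z$, let $m$ be the uniform probability measure on $\T$, and let $\io:=\sqrt{-1}$. The spectral measure of the process is the finite measure $\nu$ on $\T^2$ with
\[
 \E(X_{0,0}X_{u,v})=\int_{\T^2}e^{\io(ux+vy)}\,\nu(dx,dy),\qquad u,v\in\Z.
\]
It is invariant under $(x,y)\mapsto(-x,-y)$. Nothing else is assumed about it.

\subsection{The empirical spectral distribution}\label{ss:esd}

Put $\mu_N:=\esd(W_N/\sqrt N)$. The measures $\E\mu_N$ have bounded second moments, so the set $\mathcal L(\nu)$ of their weak limit points is not empty. Let $\tilde\nu$ be the sum of $\nu$ and its image under $(x,y)\mapsto(y,x)$, and define
\begin{equation}\label{kappa}
 \kappa(\nu):=\sup\bigl\{m(A)+m(B)-1:\ A,B\subset\T\text{ Borel},\ \tilde\nu(A\times B)=0\bigr\}.
\end{equation}
The choice $A=\emptyset$, $B=\T$ shows that $0\le\kappa(\nu)\le1$.

\begin{theorem}\label{t1}
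For every centered stationary Gaussian process, the L\'evy distance between $\mu_N$ and $\E\mu_N$ tends to zero almost surely. Every $\mu\in\mathcal L(\nu)$ has the form
\[
 \mu(dx)=\kappa(\nu)\,\delta_0(dx)+\rho_\mu(x)\,dx,\qquad \rho_\mu\in L^1(\R).
\]
\end{theorem}

We do not assert that $\mathcal L(\nu)$ is a single point. The theorem applies to each of its elements, and in particular to the limiting spectral distribution whenever one exists.

\subsection{General Gaussian matrices}\label{ss:general}

Every centered Hermitian matrix with jointly Gaussian entries can be written as a finite sum
\begin{equation}\label{series}
 H_N=\sum_kg_kA_{k,N},
\end{equation}
with i.i.d.\ $N(0,1)$ variables $g_k$ and deterministic $N\times N$ Hermitian matrices $A_{k,N}$. The representation is not unique, and the next result needs only one good representation. We write $\|A\|_1:=\Tr|A|$ for the trace norm.

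\begin{theorem}\label{t2}
Suppose that
\begin{equation}\label{cond}
 \sup_N\frac1N\sum_k\|A_{k,N}\|_1^2<\infty.
\end{equation}
Then the L\'evy distance between $\esd(H_N)$ and $\E\,\esd(H_N)$ tends to zero almost surely, and every weak limit point of $\E\,\esd(H_N)$ is absolutely continuous on $\R\setminus\{0\}$.
\end{theorem}

The number of summands is not restricted. If the $A_{k,N}$ have bounded rank, then \eqref{cond} only says that the second moment of $\E\,\esd(H_N)$ is bounded. The order of growth in \eqref{cond} cannot be relaxed at all.

\begin{prop}\label{sharp}
Let $0<K_N\to\infty$, and let $\mu$ be any symmetric probability measure on $\R$. There are real symmetric matrices \eqref{series} with $\sum_k\|A_{k,N}\|_1^2\le K_NN$ and $\E\,\esd(H_N)\to\mu$ weakly.
\end{prop}

For independent complex entries, the density can be bounded without passing to a limit.

\begin{theorem}\label{t3}
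Let $H$ be an $N\times N$ Hermitian matrix whose entries on and above the diagonal are independent centered Gaussian variables, those above the diagonal being complex and circularly symmetric. The variances are arbitrary and may vanish. Then for every Borel set $B\subset\R\setminus\{0\}$,
\[
 \E\,\esd(H)(B)\le3\int_B\frac{dx}{|x|}.
\]
\end{theorem}

The hypothesis is invariant under scaling, so the order $1/|x|$ is optimal. The semicircle law shows that $3$ cannot be replaced by a number below $1/\pi$. We do not know whether such a bound holds for real entries. For those we have only Theorem \ref{t2}.

\subsection{Long range dependence}\label{ss:lrd}

\citet{CHS} call a process short range dependent if $\nu$ is absolutely continuous, and long range dependent if $\nu$ is discrete. One reason is that, of these two kinds, only the first gives a non-trivial limit for $\mu_N$. Theorem \ref{t1} settles this question for all processes: the limiting proportion of eigenvalues of order $\sqrt N$ always exists and equals $1-\kappa(\nu)$; see Corollary \ref{cor}.

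This number is the least total length of a family of rows and columns of $\T^2$ which carries $\tilde\nu$. It depends only on the null sets of $\nu$. It vanishes for discrete $\nu$ and is positive for non-zero absolutely continuous $\nu$, while for singular continuous $\nu$ it takes every value in $[0,1]$. Thus the boundary seen by the empirical spectral distribution runs through the singular continuous measures, and Corollary \ref{cor}(2) locates it.

\section{A corollary and examples}\label{sec:examples}

\begin{corollary}\label{cor}
The following hold for every centered stationary Gaussian process.
\begin{enumerate}
\item Almost surely, $\lim_{\vep\downarrow0}\limsup_{N\to\infty}|\mu_N([-\vep,\vep])-\kappa(\nu)|=0$.
\item $\mu_N\to\delta_0$ almost surely if and only if $\nu$ is carried by $(F\times\T)\cup(\T\times F)$ for some $F$ with $m(F)=0$.
\item A law $\mu\in\mathcal L(\nu)$ is absolutely continuous if and only if $\tilde\nu(A\times B)>0$ whenever $m(A)+m(B)>1$.
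\end{enumerate}
\end{corollary}

\begin{proof}
Almost surely $(\mu_N)$ is tight with set of limit points $\mathcal L(\nu)$, so $\liminf_N\mu_N((-\vep,\vep))\ge\kappa(\nu)$ for all $\vep>0$. If $\mu_{N_n}([-\vep_n,\vep_n])\ge\kappa(\nu)+\delta$ with $N_n\to\infty$ and $\vep_n\to0$, then some limit point has an atom of at least $\kappa(\nu)+\delta$ at zero, so $\delta\le0$. This proves (1).

A set $F$ as in (2) gives $\kappa(\nu)=1$. Conversely, if $\kappa(\nu)=1$, then $\nu$ is carried by $(F_n\times\T)\cup(\T\times F_n)$ for sets with $m(F_n)\le2^{-n}$, and $F:=\limsup F_n$ works. Claim (3) is immediate.
\end{proof}

\begin{example}
Let $(\xi_n)$ be i.i.d.\ $N(0,1)$. The choices $X_{j,k}=\xi_{j+k}/2$ and $X_{j,k}=\xi_{j-k}/\sqrt2$ give the Hankel and Toeplitz limits of \citet{BDJ}. Here $\nu$ is uniform on $\{y=x\}$ and on $\{y=-x\}$ respectively. In both cases $\kappa(\nu)=0$, so both limits are absolutely continuous. If $\nu$ is uniform on $\{(x,x):|x|\le a\}$ with $0<a\le\pi$, then $\kappa(\nu)=1-a/\pi$. If $\nu$ is a product with a singular continuous factor, then $\kappa(\nu)=1$.
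\end{example}

\begin{example}
Let $X$ be the random plane wave of wave number $r\le\pi$ sampled on $\Z^2$, so that $\nu$ is uniform on the circle of radius $r$. Then $\tilde\nu(A\times B)=0$ exactly when, for almost every $\vartheta\in(0,\pi/2)$, either $A$ misses both points $\pm r\cos\vartheta$ or $B$ misses both points $\pm r\sin\vartheta$. Hence the absolutely continuous part of every limit law has mass
\[
 1-\kappa(\nu)=\frac r\pi\int_0^{\pi/2}\min(\sin\vartheta,\cos\vartheta)\,d\vartheta=\frac{(2-\sqrt2)\,r}\pi.
\]
\end{example}

\begin{example}
Let $\nu$ have density $f(x,y)=\one(|x|^{1/2}+|y|^{1/2}\le\pi^{1/2})$ on $[-\pi,\pi]^2$. Both marginals of $\nu$ are equivalent to $m$. Nevertheless $\mu_f(\{0\})=1/2$, the supremum in \eqref{kappa} being attained at $A=B=\{|x|>\pi/4\}$.
\end{example}

\begin{example}
A real symmetric matrix with independent centered Gaussian entries of variances $s_{ij}$ is a series with coefficients of rank at most two. Theorem \ref{t2} applies as soon as $\sum_{i,j}s_{ij}=O(N)$, and it applies equally to the associated Laplacian. This covers standard Gaussian weights on any sequence of graphs of bounded average degree.
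\end{example}

\begin{example}
Let $Z$ be any circularly symmetric complex Gaussian process which is stationary on $(\Z/N\Z)^2$. In the Fourier basis the matrix $Z$ has independent entries. By Theorem \ref{t3}, the mean eigenvalue density of $Z+Z^*$ is at most $3/|x|$, whatever the correlations.
\end{example}

\section{Proofs}\label{sec:proofs}

The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $\tr:=N^{-1}\Tr$. For a random matrix $Y$ put $[Y]_p:=(\E\tr|Y|^p)^{1/p}$. If $P$ is a projection with $\tr(I-P)\le1/L$, then $Y-PYP$ has rank at most $2N/L$, and so
\begin{equation}\label{cut}
 [Y-PYP]_1\le\sqrt{2/L}\,[Y]_2.
\end{equation}
Whenever a limit point $\mu$ is under discussion, we fix a free ultrafilter $\omega$ on $\mathbb N$ along which $\E\,\esd(H_N)\to\mu$. Limits in $N$ along it are written $\lim_\omega$.

\subsection{Proofs of Theorem \ref{t2} and Proposition \ref{sharp}}

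We study the signed measure $x\,\mu(dx)$ through $\E\tr H\phi(H)$, and split the first factor $H$ according to the eigenvalues of its covariance operator. The directions of small variance are almost free, and contribute a density of size at most $2/\pi$. There are only $O(N)$ directions of large variance. These are rewritten with coefficients of bounded trace norm and treated by spectral shift bounds. The thresholds are chosen so that the directions in between carry little variance.

We drop the index $N$ and assume, after scaling, that $\sum_k\|A_k\|_1^2\le N$ and that no $A_k$ is zero. For a real vector $\beta$ put $\cA\beta:=\sum_k\beta_kA_k$, so that $H=\cA g$. The Gram matrix $\Gamma:=(\Tr A_kA_l)_{k,l}$ is real and non-negative definite, and $\Tr\Gamma\le N$. For an interval $J$ let
\[
 H^J:=\cA\,\one_J(\Gamma)g,\qquad\theta_N(J):=[H^J]_2^2=N^{-1}\Tr\bigl(\Gamma\one_J(\Gamma)\bigr).
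\]
Disjoint intervals give independent matrices, and $\theta_N$ is a measure of mass at most one.

Two facts from the literature are needed. The first is Theorem 2.8 of \citet{BBH}, combined with the equation for the matrix Stieltjes transform of a semicircular element from \citet{HT}.

\begin{fact}\label{free}
Let $A_0,C_1,\dots,C_n$ be Hermitian, let $\cR(B):=\sum_kC_kBC_k$, and let $\im z>0$. There is an invertible matrix $M$ with $\im M:=(M-M^*)/2\io\ge0$ and $M^{-1}=A_0-z-\cR(M)$, such that
\[
 \Bigl\|\E\Bigl(A_0+\sum_kg_kC_k-z\Bigr)^{-1}-M\Bigr\|\le\frac{\|(\Tr C_kC_l)_{k,l}\|\,\|\sum_kC_k^2\|}{(\im z)^5}.
\]
\end{fact}

The second collects standard perturbation bounds; the rank bound is Theorem A.43 of \citet{BS}. Call $\phi:\R\to\R$ \emph{admissible} if it is bounded, integrable, and has a bounded continuous derivative.

\begin{fact}\label{pert}
Let $A,D$ be Hermitian and let $\Phi$ be a primitive of an admissible $\phi$. Then $\frac d{dt}\Tr\Phi(A+tD)=\Tr D\phi(A+tD)$, and
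\begin{align*}
 \|\phi(A+D)-\phi(A)\|_2&\le\|\phi'\|_\infty\|D\|_2,\\
 |\Tr\Phi(A+D)-\Tr\Phi(A)|&\le\min\bigl\{\rank(D)\|\phi\|_{L^1},\ \|D\|_1\|\phi\|_\infty\bigr\}.
\end{align*}
\end{fact}

We begin with the directions of small variance.

\begin{lemma}\label{light}
For all $s>0$ and all $z$ with $\eta:=\im z>0$,
\[
 \bigl|\im\E\tr H^{[0,s]}(H-z)^{-1}\bigr|\le2+5s^{1/4}\eta^{-1}+s^{1/2}(1+|z|)\eta^{-5}.
\]
\end{lemma}

\begin{proof}
Put $Y:=H^{[0,s]}$, $A_0:=H-Y$, $L:=s^{-1/2}$ and $P:=\one_{[0,L]}(\E Y^2)$. Then $\tr(I-P)\le1/L$. Let $G:=(H-z)^{-1}$ and $G':=(A_0+PYP-z)^{-1}$. The difference $G-G'$ has rank at most $2N/L$ and norm at most $2/\eta$. By \eqref{cut} and the Cauchy--Schwarz inequality,
\[
 |\E\tr YG-\E\tr PYPG'|\le3\sqrt{2/L}\,\eta^{-1}\le5s^{1/4}\eta^{-1}.
\]

Write $PYP=\sum_kg_kC_k$. The Gram matrix of the $C_k$ is at most $\Gamma\one_{[0,s]}(\Gamma)$, so its norm is at most $s$. Also $\|\sum_kC_k^2\|\le L$. Condition on $A_0$, which is independent of $Y$, and let $M$ be given by Fact \ref{free}. We have
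\[
 \tr PYPG'=1-\tr(A_0-z)G',\qquad 1-\tr(A_0-z)M=-\tr\cR(M)M.
\]
Since $[A_0]_1\le1$, it follows that
\[
 |\E\tr PYPG'+\E\tr\cR(M)M|\le(1+|z|)\,sL\,\eta^{-5}.
\]

It remains to show that $|\im\tr\cR(M)M|\le2$. Put $D:=\cR(\im M)\ge0$ and $T:=D^{1/2}MD^{1/2}$. The map $\cR$ preserves Hermitian matrices and satisfies $\tr\cR(B)B'=\tr B\cR(B')$. Hence $\im\tr\cR(M)M=2\re\tr T$. The equation for $M$ gives $\im M=M^*(\eta+D)M$. Thus $\im T\ge T^*T$, which forces $\|T\|\le1$.
\end{proof}

Next come the directions of large variance.

\begin{lemma}\label{heavy}
For all $t,\vep>0$ there is $C<\infty$ such that for every admissible $\phi$,
\[
 \lim_\omega\bigl|\E\tr H^{(t,\infty)}\phi(H)\bigr|\le C\|\phi\|_{L^1}+\vep\|\phi\|_\infty.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: new coefficients.} Choose $L,\delta>0$ with $\sqrt{2/L}+\sqrt{\delta/t}\le\vep/2$. Put
\[
 \Sigma:=\sum_l\|A_l\|_1|A_l|,\qquad P:=\one_{[0,L]}(\Sigma).
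\]
As $\tr\Sigma\le1$, we have $\tr(I-P)\le1/L$. For Hermitian $B=PBP$, the inequalities $|\Tr A_lB|\le\Tr(|A_l||B|)\le\|A_l\|_1\|B\|_1$ give
\begin{equation}\label{sigma}
 \sum_l|\Tr A_lB|\,\|A_l\|_1\le\Tr(\Sigma|B|)\le L\|B\|_1,\qquad\sum_l(\Tr A_lB)^2\le L\|B\|_1^2.
\end{equation}
Let $\Gamma'$ be the Gram matrix of the matrices $PA_kP$. Put $w_k:=\sqrt L\|A_k\|_1$, let $\beta_k$ be the $k$-th column of $\Gamma'$ divided by $w_k$, and let $D_k:=\cA\beta_k$. By \eqref{sigma} with $B=PA_kP$,
\begin{equation}\label{coeff}
 |\beta_k|\le1,\qquad\|D_k\|_1\le\sqrt L,\qquad\sum_kw_k^2\le LN.
\end{equation}

Let $\Pi:=\one_{(t,\infty)}(\Gamma)$, a projection of rank at most $N/t$, and let $\Pi':=\one_{(\delta,\infty)}(\Gamma')$. Put $K:=(\Gamma')^{-1}\Pi'\Pi$, the inverse being taken on the range of $\Pi'$. Then $\|K\|\le1/\delta$ and $\|K\|_2^2\le N/(t\delta^2)$. With $\xi:=Kg$, define
\[
 Z:=\cA\Pi'\Pi g=\cA\Gamma'\xi=\sum_kw_k\xi_kD_k.
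\]
The difference $Y:=H^{(t,\infty)}-Z=\cA(I-\Pi')\Pi g$ satisfies $[Y]_2\le1$ and
\[
 [PYP]_2^2=N^{-1}\Tr\bigl(\Pi(I-\Pi')\Gamma'(I-\Pi')\Pi\bigr)\le\delta/t.
\]
By \eqref{cut}, $[Y]_1\le\vep/2$. It therefore suffices to prove the lemma for $Z$, with $\vep/2$ in place of $\vep$.

\emph{Step 2: truncation in rank.} Put $b_k:=(\E\xi_k^2)^{1/2}$ and $c_k:=w_kb_k/N$. By the Cauchy--Schwarz inequality, $\sum_kc_k\le c:=\sqrt{L/t}/\delta$. Let $s_1(D)\ge s_2(D)\ge\cdots$ be the singular values of $D$, followed by zeros, and put
\[
 \bar s_n:=\lim_\omega\sum_kc_ks_n(D_k).
\]
By \eqref{coeff}, $\sum_n\bar s_n\le c\sqrt L$. Fix $r$ with $\sum_{n>r}\bar s_n\le\vep/4$. This $r$ does not depend on $\phi$.

For $R>r$, let $D_k^R$ be obtained from $D_k$ by keeping its $R$ eigenvalues of largest modulus. Then $\|D_k-D_k^R\|_2^2\le\|D_k\|_1^2/R\le L/R$. The covariance matrix of $\xi$ has norm at most $\delta^{-2}$, so
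\begin{equation}\label{err1}
 \Bigl[Z-\sum_kw_k\xi_kD_k^R\Bigr]_2^2\le\frac1{\delta^2N}\sum_kw_k^2\|D_k-D_k^R\|_2^2\le\frac{L^2}{\delta^2R}.
\end{equation}

\emph{Step 3: integration by parts.} Fix $k$. Since $|\beta_k|\le1$, we may realize $g$ as $g'+\gamma\beta_k$, where $\gamma$ is $N(0,1)$ and $g'$ is an independent centered Gaussian vector. Then $H=\cA g'+\gamma D_k$ and $\xi_k=(Kg')_k+a\gamma$, with a constant $a$ satisfying $|a|\le b_k$. Let $\Phi'=\phi$ and
\[
 \Xi(\gamma):=\Tr\Phi(\cA g'+\gamma D_k^R)-\Tr\Phi(\cA g').
\]
By Fact \ref{pert},
\begin{equation}\label{err2}
 \bigl|\E\xi_k\Tr D_k^R\phi(H)-\E\xi_k\Xi'(\gamma)\bigr|\le b_k\|D_k^R\|_2\|\phi'\|_\infty\|D_k-D_k^R\|_2\le\frac{b_kL\|\phi'\|_\infty}{\sqrt R}.
\end{equation}
Use the rank bound of the same fact for the first $r$ eigenvalues of $D_k^R$, and the trace norm bound for the others. This gives
\[
 |\Xi(\gamma)|\le r\|\phi\|_{L^1}+|\gamma|\,\|\phi\|_\infty\sum_{r<n\le R}s_n(D_k).
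\]
Integration by parts in $\gamma$ yields $\E\xi_k\Xi'(\gamma)=\E(\gamma\xi_k-a)\Xi(\gamma)$, and $\E(\gamma\xi_k-a)^2=b_k^2+a^2\le2b_k^2$. Hence
\begin{equation}\label{main}
 |\E\xi_k\Xi'(\gamma)|\le2b_k\Bigl(r\|\phi\|_{L^1}+\|\phi\|_\infty\sum_{r<n\le R}s_n(D_k)\Bigr).
\end{equation}
Multiply \eqref{err2} and \eqref{main} by $w_k/N$, sum over $k$, and use \eqref{err1}. The sum over $n$ is finite, so it commutes with $\lim_\omega$, and
\[
 \lim_\omega|\E\tr Z\phi(H)|\le2cr\|\phi\|_{L^1}+\frac\vep2\|\phi\|_\infty+\frac L{\sqrt R}\Bigl(\frac{\|\phi\|_\infty}\delta+c\|\phi'\|_\infty\Bigr).
\]
Letting $R\to\infty$ proves the lemma with $C=2cr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $\phi\in C_c^1(\R)$, the gradient of $g\mapsto\tr\phi(\cA g)$ has squared length at most $N^{-2}\|\phi'\|_\infty^2\sum_k\|A_k\|_1^2\le\|\phi'\|_\infty^2/N$. By Gaussian concentration and the Borel--Cantelli lemma, $\tr\phi(H)-\E\tr\phi(H)\to0$ almost surely. Apply this to a countable dense set of functions $\phi$. Since $[H]_2\le1$, the mean measures are tight, and the first claim follows.

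Let $\mu$ be a limit point and let $\vep>0$. Let $\theta$ be the weak limit of $\theta_N$ on $[0,\infty]$ along $\omega$, and choose $t>0$ with $\theta((0,t])\le\vep^2$. For every $0<s<t$,
\begin{equation}\label{middle}
 \lim_\omega\,[H^{(s,t]}]_2^2\le\theta([s,t])\le\vep^2.
\end{equation}
Let $C$ be given by Lemma \ref{heavy}. For real $\psi\in C_c(\R)$ and $\eta>0$, the function
\[
 \phi(x):=\frac1\pi\int\psi(y)\im\frac1{x-y-\io\eta}\,dy
\]
is admissible, with $\|\phi\|_{L^1}\le\|\psi\|_{L^1}$ and $\|\phi\|_\infty\le\|\psi\|_\infty$. As $x\phi(x)$ is bounded and continuous, $\int x\phi(x)\,\mu(dx)=\lim_\omega\E\tr H\phi(H)$. Split the first factor as $H^{[0,s]}+H^{(s,t]}+H^{(t,\infty)}$ and apply Lemma \ref{light}, \eqref{middle} and Lemma \ref{heavy} respectively. Letting $s\to0$ and then $\eta\to0$, we obtain
\[
 \Bigl|\int x\psi(x)\,\mu(dx)\Bigr|\le\Bigl(\frac2\pi+C\Bigr)\|\psi\|_{L^1}+2\vep\|\psi\|_\infty.
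\]
Let $F$ be a compact Lebesgue null subset of $(0,\infty)$ or of $(-\infty,0)$. Taking $[0,1]$-valued functions $\psi\downarrow\one_F$ gives $\int_F|x|\,\mu(dx)\le2\vep$. Since $\vep$ is arbitrary, $\mu(F)=0$. Inner regularity completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
For each $n$ there are $n$ anticommuting, traceless, real symmetric involutions $J_1,\dots,J_n$ of size $2^n$, given by the usual tensor products of Pauli matrices. The block $an^{-1/2}\sum_kg_kJ_k$ has the two eigenvalues $\pm a|g|/\sqrt n$ with equal multiplicities. The squared trace norms of its coefficients sum to $a^24^n$.

Let $n=n_N\to\infty$ so slowly that $2^n=o(N)$ and $n^22^n\le K_N$ for large $N$. Let $H_N$ be the direct sum of $\lfloor N/2^n\rfloor$ independent blocks and a zero block. Choose their parameters $a\in[-n,n]$ so that their empirical distribution tends to $\mu$. The trace norm condition holds. Since $|g|/\sqrt n\to1$ in probability and $\mu$ is symmetric, $\E\,\esd(H_N)\to\mu$. For small $N$ take $H_N=0$.
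\end{proof}

\subsection{Proof of Theorem \ref{t1}}

From now on $H_N:=W_N/\sqrt N$. Put
\[
 e_x:=N^{-1/2}(e^{\io jx})_{1\le j\le N},\qquad B_{x,y}:=e_xe_y^T+e_ye_x^T,
\]
and note that $N\int e_xe_x^*\,m(dx)=I$. By the spectral representation, $H_N$ has the law of
\begin{equation}\label{rep}
 \sqrt N\int\frac{B_{x,y}+B_{-x,-y}}2\,d\zeta_1+\sqrt N\int\frac{B_{x,y}-B_{-x,-y}}{2\io}\,d\zeta_2,
\end{equation}
where $\zeta_1,\zeta_2$ are independent real white noises with control measure $\nu$.

For fixed $N$ this law depends on finitely many Fourier coefficients of $\nu$. By Carath\'eodory's theorem, $\nu$ may be replaced in \eqref{rep} by a finitely supported measure of the same mass. As $\|B_{x,y}\|_1\le2$, we get a series \eqref{series} with $\sum_k\|A_k\|_1^2\le8N\nu(\T^2)$. Theorem \ref{t2} now gives all of Theorem \ref{t1} except the identity
\begin{equation}\label{atom}
 \mu(\{0\})=\kappa(\nu).
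\end{equation}

The difficulty in \eqref{atom} is that $\mu(\{0\})$ counts all eigenvalues which tend to zero, however slowly. We therefore pass to an ultraproduct, where they become a true kernel. A zero-one law shows that the set of frequencies present in this kernel is not random. An argument like the proof of K\"onig's theorem then bounds the size of the kernel.

Since $B_{x,y}=B_{y,x}$, we may and do assume that $\nu=\tilde\nu/2$. By \eqref{rep} and the parallelogram law, for deterministic matrices $a,b$,
\begin{equation}\label{iso}
 [aH_Nb]_2^2=\int\|aB_{x,y}b\|_2^2\,\nu(dx,dy).
\end{equation}
Call a measure $\sigma$ on $\T^2$ a \emph{matching} if both its marginals are at most $m$ and $\sigma\le K\nu$ for some $K<\infty$. The next fact is a measurable form of K\"onig's theorem, close to a result of \citet{HS}. A proof is given in the Appendix.

\begin{fact}\label{konig}
The supremum of $\sigma(\T^2)$ over all matchings is $1-\kappa(\nu)$.
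\end{fact}

Fix a matching $\sigma\le K\nu$. By averaging, we may assume that it is invariant under $(x,y)\mapsto(-x,-y)$. We work on a product space carrying the following independent objects: the process $X$, a copy $X'$, a uniform point $U$ of $\T$, and two further Gaussian processes with spectral measures $\sigma$ and $\nu-\sigma/K$. The scaled matrices of the four processes are $H_N$, $H_N'$, $H_N^\sigma$ and $H_N''$.

Let $(\cM,\tau)$ be the tracial ultraproduct along $\omega$ of the algebras of bounded random $N\times N$ matrices. Its elements are uniformly bounded sequences $(a_N)$ modulo those with $\lim_\omega[a_N]_2=0$, and $\tau(a)=\lim_\omega\E\tr a_N$. It is a finite von Neumann algebra, and we write $[a]_2:=\tau(a^*a)^{1/2}$ on it too. Let $\cM_0$ be the von Neumann subalgebra of sequences that depend only on $X$. For $a\ge0$, $\supp a$ denotes the support projection $\one_{(0,\infty)}(a)$.

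We use the following standard properties of the $*$-algebra $\cU$ of operators affiliated with $\cM$; see Chapter 8 of \citet{Luck} for background. Each $a\in\cU$ has a Moore--Penrose inverse $a^+$ and a rank $\rk a:=\tau(aa^+)=\tau(a^+a)$. The rank extends to matrices over $\cU$, the $n\times n$ identity having rank $n$. It obeys the usual rules for sums, products and block triangular matrices, including Sylvester's inequality. It is lower semicontinuous under convergence in measure, and $\cU$ is complete in the metric $\rk(a-b)$.

A sequence $(Y_N)$ with $\sup_N[Y_N]_2<\infty$ defines an element $Y$ of $\cU$. Indeed, $Y_N$ differs from $Y_N\one_{[0,L]}(|Y_N|)$ by a matrix of expected rank $O(N/L^2)$, so these truncations are Cauchy in rank as $L\to\infty$. For the same reason the construction respects sums, products and adjoints, and the distribution of $|Y|$ is $\lim_\omega\E\,\esd(|Y_N|)$. In this way we get $H,H',H^\sigma,H''\in\cU$. If $p\in\cM_0$ is the kernel projection of $H$, then
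\[
 \tau(p)=1-\rk H=\mu(\{0\}).
\]

We need two properties of pencils. For matrices they are classical, the second being due to \citet{Fla}. They are proved in the Appendix.

\begin{fact}\label{pencil}
Let $a,b\in\cU$, $r(t):=\rk(a+tb)$ and $r^*:=\sup_{t\in\R}r(t)$.
\begin{enumerate}
\item $r(t)=r^*$ for all but countably many $t$.
\item If $r(0)=r^*$, and $p_a,q_a$ are the kernel projections of $a$ and $a^*$, then $q_abp_a=0$.
\end{enumerate}
\end{fact}

The points $x_j:=U+2\pi j/N$, $1\le j\le N$, give an orthonormal basis $(e_{x_j})$. We identify a bounded function $h(X,X',x)$ with the matrix $\sum_jh(X,X',x_j)e_{x_j}e_{x_j}^*$, whose expected normalized trace is $\E\int h\,dm$. Bounded sequences of such functions form an abelian von Neumann subalgebra $\cS$ of $\cM$. Let $\cS_0\subset\cS$ come from the functions of $(X,x)$ alone. For $a\in\cM_0$, let $\hat a\in\cS_0$ be given by the functions $e_x^*a_Ne_x$. Then $\tau(ah)=\tau(\hat ah)$ for all $h\in\cS$, so $\hat a$ is the conditional expectation of $a$ onto $\cS$.

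The following lemma is the zero-one law.

\begin{lemma}\label{zeroone}
There is a projection $d\ge p$, represented by deterministic real matrices, such that $\supp\hat d=\supp\hat p$.
\end{lemma}

\begin{proof}
Let $s:=\supp\hat p\in\cS_0$. For a projection $s'\in\cS$, the relation $p\le s'$ is equivalent to $\tau(\hat p(1-s'))=0$. Hence $s$ is the least projection in $\cS$ above $p$.

Rotating the pair $(X,X')$ by an angle $t$ preserves its law. This gives a group of trace preserving automorphisms $\alpha_t$ of $\cM$, which extend to $\cU$, with
\[
 \alpha_t(\cS)=\cS,\qquad\alpha_t(H)=H\cos t+H'\sin t.
\]
The elements $a\in\cM$ with $[\alpha_t(a)-a]_2\to0$ as $t\to0$ form a von Neumann subalgebra. It contains $(H-\io)^{-1}$ by the resolvent identity, and hence it contains $p$. It is stable under the conditional expectation onto $\cS$, which commutes with $\alpha_t$. So it contains $\hat p$ and $s$.

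Consider $n(t):=\rk(\alpha_t(H)s)=\rk(H\alpha_{-t}(s))$. The projections $\alpha_t(s)$ commute with each other, so
\[
 |n(t)-n(t')|\le\rk\bigl(\alpha_{-t}(s)-\alpha_{-t'}(s)\bigr)=[\alpha_{-t}(s)-\alpha_{-t'}(s)]_2^2.
\]
Thus $n$ is continuous. By Fact \ref{pencil}(1) with $a=Hs$ and $b=H's$, it is constant outside a countable set. Therefore it is constant. Now $n(t)=\tau(s)-\tau(p\wedge\alpha_{-t}(s))$ and $n(0)=\tau(s)-\tau(p)$. It follows that $p\le\alpha_{-t}(s)$ for all $t$. By minimality $s\le\alpha_{-t}(s)$, and equality holds because the traces agree.

Let the functions $s_N(X,x)$ represent $s$. The identity $\alpha_{\pi/2}(s)=s$ says that
\[
 0=\lim_\omega\E\int|s_N(X,x)-s_N(X',x)|^2\,m(dx)=2\lim_\omega\int\Var s_N(X,x)\,m(dx).
\]
So $s$ is represented by matrices depending on $U$ alone.

Let $\bar p\ge0$ be the element represented by $(\E p_N)$, and put $d:=\supp\bar p$. Since $H_N$ is real, $p$ and $d$ have real representatives, and those of $d$ can be taken deterministic. From $\tau(p(1-d))=\tau(\bar p(1-d))=0$ we get $p\le d$. As $X$ and $U$ are independent, $\tau(\bar p(1-s))=\tau(p(1-s))=0$, and hence $d\le s$. Taking conditional expectations gives $\hat p\le\hat d\le s$, which proves the claim.
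\end{proof}

Let $\mathcal P$ be the abelian algebra of bounded sequences of functions $h_N(X,x,y)$, modulo those with $\lim_\omega\E\int|h_N|^2\,d\sigma=0$. The marginals of $\sigma$ are at most $m$. Hence the substitutions $h\mapsto h(x)$ and $h\mapsto h(y)$ are well defined $*$-homomorphisms from $\cS_0$ to $\mathcal P$. They are continuous in $L^2$, so they preserve support projections.

\begin{lemma}\label{orth}
Let $d$ be as in Lemma \ref{zeroone}, and let $q\in\cM_0$ be the kernel projection of $(Hd)^*$. Then $\hat q(x)\hat d(y)=0$ in $\mathcal P$.
\end{lemma}

\begin{proof}
Each of $H_N^\pm:=H_N''\pm K^{-1/2}H_N^\sigma$ is an independent copy of $H_N$. So $H_N+tH_N^\pm$ has the law of $\sqrt{1+t^2}\,H_N$. Because $d$ is deterministic, neither $\rk(H+tH^\pm)$ nor $\rk(Hd+tH^\pm d)$ depends on $t$. Since $dp=p$ and $Hdp=0$, Fact \ref{pencil}(2) gives $pH^\pm p=0$ and $qH^\pm p=0$. Subtracting,
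\begin{equation}\label{vanish}
 pH^\sigma p=0,\qquad qH^\sigma p=0.
\end{equation}

By \eqref{iso} and the bound on the marginals, $\|\E(H_N^\sigma)^2\|\le4$. Wick's formula then gives $[H_N^\sigma]_4^4\le3\cdot4^2$. Choose real projections $p_N,q_N$, depending only on $X$, which represent $p$ and $q$. By the fourth moment bound, \eqref{vanish} implies that $[p_NH_N^\sigma p_N]_2$ and $[q_NH_N^\sigma p_N]_2$ tend to zero along $\omega$. Conditioning on $X$ and using \eqref{iso} with $\sigma$, we get
\begin{equation}\label{vanish2}
 \lim_\omega\E\int\bigl(\|p_NB_{x,y}p_N\|_2^2+\|q_NB_{x,y}p_N\|_2^2\bigr)\,\sigma(dx,dy)=0.
\end{equation}

Put $u:=p_Ne_x$ and $v:=p_Ne_y$. As $p_N$ is real,
\[
 \|p_NB_{x,y}p_N\|_2^2=\|uv^T+vu^T\|_2^2=2|u|^2|v|^2+2|u^*v|^2\ge|u|^2|v|^2.
\]
Also $q_NB_{x,y}p_N=(q_Ne_x)v^T+(q_Ne_y)u^T$, so $|q_Ne_x||v|\le\|q_NB_{x,y}p_N\|_2+|u|$. Multiplying by $|v|\le1$ gives
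\[
 |q_Ne_x|\,|v|^2\le\|q_NB_{x,y}p_N\|_2+\|p_NB_{x,y}p_N\|_2.
\]
The functions $|q_Ne_x|^2$ and $|v|^2$ represent $\hat q(x)$ and $\hat p(y)$. By \eqref{vanish2}, $\hat q(x)\hat p(y)=0$. The claim follows because $\hat d(y)$ and $\hat p(y)$ have the same support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Only \eqref{atom} remains. Both $\hat q$ and $\hat d$ lie between $0$ and $1$, so Lemma \ref{orth} gives $1\le(1-\hat q(x))+(1-\hat d(y))$ in $\mathcal P$. Integrate, and use the bound on the marginals of $\sigma$:
\[
 \sigma(\T^2)\le(1-\tau(q))+(1-\tau(d)).
\]
As $p\le d$, we have $1-\tau(q)=\rk(Hd)=\tau(d)-\tau(p)$. Hence $\sigma(\T^2)\le1-\mu(\{0\})$. The matching was arbitrary, so Fact \ref{konig} yields $\mu(\{0\})\le\kappa(\nu)$.

For the converse, let $\nu(A\times B)=0$. By inner regularity we may take $A$ and $B$ compact. Put $T_A:=N\int_Ae_xe_x^*\,m(dx)$, so that $0\le T_A\le I$ and $\tr T_A=m(A)$. For $x\notin A$, the decay of the Fej\'er kernel gives $|T_Ae_x|^2\le e_x^*T_Ae_x\to0$. By \eqref{iso}, the symmetry of $\nu$ and dominated convergence,
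\[
 [T_AH_NT_B^T]_2^2\le4\int|T_Ae_x|^2|T_Be_y|^2\,\nu(dx,dy)\to0.
\]
So the elements $a,b\in\cM$ represented by $T_A$ and $T_B^T$ satisfy $aHb=0$. Moreover $\rk a\ge\tau(a)=m(A)$ and $\rk b\ge m(B)$. Sylvester's inequality gives $\rk a+\rk H+\rk b\le2$, that is, $\mu(\{0\})\ge m(A)+m(B)-1$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

We write each eigenvalue as a sum of $N$ terms, one for each row. The terms are arranged so that each can be bounded by averaging over its own row only. Put $s_{ij}:=\E|H_{ij}|^2$. The arrangement rests on the following deterministic identity, which uses only $s_{ij}=s_{ji}$.

\begin{lemma}\label{commute}
Let $\lambda$ be a simple eigenvalue of a Hermitian matrix $H$, with a unit eigenvector $u$ having no zero entry. Delete row and column $j$ of $H-\lambda$, invert, and fill the deleted places with zeros; call the result $G^j$. Then
\[
 \sum_{i,j}s_{ij}|u_j|^2G^j_{ii}=2\re\sum_{i,j}s_{ij}|u_j|^2\,\bar u_i(G^ju)_i.
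\]
\end{lemma}

\begin{proof}
Let $V:=(H-\lambda)^+$, and let $v_j$ be the $j$-th coordinate vector divided by $\bar u_j$, so that $u^*v_j=1$. The matrix $(I-uv_j^*)V(I-v_ju^*)$ is Hermitian and its $j$-th row is zero. Multiplying it on the left by $H-\lambda$ gives $I-v_ju^*$, which agrees with $I$ outside row $j$. Hence the minor is invertible and this matrix is $G^j$. With $\Lambda_{ij}:=v_i^*Vv_j$, and using $Vu=0$, we find
\begin{equation}\label{lambda}
 G^j_{ii}=|u_i|^2(\Lambda_{ii}+\Lambda_{jj}-2\re\Lambda_{ij}),\qquad\bar u_i(G^ju)_i=|u_i|^2(\Lambda_{jj}-\Lambda_{ij}).
\end{equation}
The claim follows because $s_{ij}|u_i|^2|u_j|^2$ is symmetric in $i$ and $j$.
\end{proof}

The averages over one row are bounded by the next lemma. This is where complex entries are needed.

\begin{lemma}\label{row}
Let $g$ be a standard complex Gaussian vector, $\varphi$ a centered normal density, $Q$ a Hermitian matrix and $Q'\ge0$. For every $x\in\R$,
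\[
 |x+\Tr Q|\;\E\varphi(x+g^*Qg)\le1,\qquad\Bigl|\E\,\varphi(x+g^*Qg)\frac{g^*QQ'g}{1+g^*Q'g}\Bigr|\le1.
\]
\end{lemma}

\begin{proof}
The function $\varrho(x):=\E\varphi(x+g^*Qg)$ is the density of $h-g^*Qg$, where $h$ is independent of $g$ and has density $\varphi$. The variable $g^*Qg$ is a linear combination of independent exponential variables. So $\varrho$ is positive, continuous and log-concave, with mean $a:=-\Tr Q$. Suppose that $x<a$; the other case follows by reflection. The tail $\bar F(y):=\int_y^\infty\varrho$ is log-concave and at most one, so $\bar F(y)\le e^{-(y-x)\varrho(x)}$ for $y\ge x$. Hence $a-x\le\int_x^\infty\bar F\le1/\varrho(x)$. This is the first bound.

Let $w:=1+g^*Q'g$, and let $\partial_i,\bar\partial_i$ be the Wirtinger derivatives in $g_i$. Put
\[
 \alpha:=\sum_i\bar g_i\bar\partial_i\log w=\frac{g^*Q'g}w\in[0,1],\qquad\beta:=\sum_i\partial_i\bar\partial_i\log w=\frac{\Tr Q'}w-\frac{|Q'g|^2}{w^2}\ge0.
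\]
For a smooth bounded $F$ whose gradient grows at most polynomially, Gaussian integration by parts gives
\[
 \E\sum_i\partial_iF\,\bar\partial_i\log w=\E F(\alpha-\beta).
\]
Taking $F=1$ shows that $\E\beta=\E\alpha\le1$. Now take $F:=\int_{-\infty}^{x+g^*Qg}\varphi$. The left side becomes the second expectation in the lemma. As $0\le F\le1$, the right side lies in $[-1,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
It suffices to prove that for all $\psi\in C_c(\R)$,
\begin{equation}\label{goal}
 |\E\Tr H\psi(H)|\le3N\|\psi\|_{L^1}.
\end{equation}
The left side is continuous in the variances, so we may assume that all $s_{ij}>0$. Then, almost surely, every eigenvalue is simple and no eigenvector has a zero entry. Sums over $(\lambda,u)$ below run over the $N$ eigenvalues with their unit eigenvectors.

Fix $j$. Let $H^{(j)}$ be the minor without row and column $j$, and let $G(x):=(H^{(j)}-x)^{-1}$. Let $S$ be the diagonal matrix with entries $(s_{ij})_{i\ne j}$. Write $(H_{ij})_{i\ne j}=S^{1/2}g$ with $g$ standard complex Gaussian, and put
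\[
 Q(x):=S^{1/2}G(x)S^{1/2},\qquad Q'(x)=S^{1/2}G(x)^2S^{1/2}\ge0.
\]
By the Schur complement formula, the eigenvalues of $H$ are the solutions of $\lambda+g^*Q(\lambda)g=H_{jj}$. The eigenvectors satisfy $(u_i)_{i\ne j}=-u_jG(\lambda)S^{1/2}g$, so $|u_j|^{-2}=1+g^*Q'(\lambda)g$. This is the derivative of $x+g^*Q(x)g$ at $x=\lambda$. Let $\varphi$ be the density of $H_{jj}$, and change variables from $H_{jj}$ to $\lambda$. For every non-negative function $F$ of $(x,g,H^{(j)})$ we get
\begin{equation}\label{avg}
 \E\sum_{(\lambda,u)}|u_j|^2F(\lambda)=\int_\R\E\bigl[\varphi(x+g^*Q(x)g)F(x)\bigr]\,dx.
\end{equation}
The same holds for signed $F$ if either side is finite for $|F|$.

Define
\[
 a_j(x):=x+\Tr Q(x),\qquad b_j(x):=\frac{2\re g^*Q(x)Q'(x)g}{1+g^*Q'(x)g}.
\]
At an eigenvalue, $a_j(\lambda)=\lambda+\sum_is_{ij}G^j_{ii}$ and $b_j(\lambda)=2\re\sum_is_{ij}\bar u_i(G^ju)_i$. By Lemma \ref{commute},
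\begin{equation}\label{split}
 \lambda=\sum_j|u_j|^2\bigl(a_j(\lambda)-b_j(\lambda)\bigr).
\end{equation}

Apply \eqref{avg}, condition on $H^{(j)}$, and use the first bound of Lemma \ref{row}. This gives
\[
 \E\sum_{(\lambda,u)}|u_j|^2|\psi(\lambda)a_j(\lambda)|\le\|\psi\|_{L^1}.
\]
By \eqref{lambda}, $|u_j|^2|b_j(\lambda)|$ is at most a constant, depending on $N$ and the variances, divided by the smallest gap between eigenvalues of $H$. This is integrable, because the density of $H$ is bounded by a multiple of a GUE density, whose joint eigenvalue density contains the squared Vandermonde determinant. So \eqref{avg} applies to $F=\psi b_j$. The second bound of Lemma \ref{row} then gives
\[
 \Bigl|\E\sum_{(\lambda,u)}|u_j|^2\psi(\lambda)b_j(\lambda)\Bigr|\le2\|\psi\|_{L^1}.
\]
Summing over $j$ and using \eqref{split} proves \eqref{goal}.
\end{proof}

\section{Appendix}

\subsection*{Proof of Fact \ref{konig}}
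Let $M$ be the supremum. If $\nu(A\times B)=0$, then every matching has mass at most $m(A^c)+m(B^c)$. So $M\le1-\kappa(\nu)$.

For $h\in L^\infty(\nu)$ with $0\le h\le K$, and bounded Borel functions $u,v\ge0$ on $\T$, put
\[
 J(h,u,v):=\int(u+v)\,dm+\int(1-u(x)-v(y))\,h\,d\nu.
\]
The infimum over $(u,v)$ is $\int h\,d\nu$ if $h\nu$ is a matching, and $-\infty$ otherwise. The functions $h$ form a weak$^*$ compact convex set. Also $J$ is affine in $(u,v)$, and affine and weak$^*$ continuous in $h$. By the minimax theorem, there are $u_K,v_K$ with
\[
 \int(u_K+v_K)\,dm+K\int(1-u_K(x)-v_K(y))_+\,d\nu\le M+\frac1K.
\]
Truncating, we may assume that they take values in $[0,1]$.

Let $\nu_1$ be the common marginal of $\nu$, and let $(u,v)$ be a weak$^*$ limit point of $(u_K,v_K)$ in $L^\infty(m+\nu_1)^2$ as $K\to\infty$. Then $\int(u+v)\,dm\le M$. Moreover $\int(1-u(x)-v(y))h\,d\nu\le0$ for all $0\le h\le1$, so $u(x)+v(y)\ge1$ for $\nu$-almost every $(x,y)$. The sets $A_t:=\{u<t\}$ and $B_t:=\{v<1-t\}$ therefore satisfy $\nu(A_t\times B_t)=0$. Hence
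\[
 1-\kappa(\nu)\le\int_0^1\bigl(m(A_t^c)+m(B_t^c)\bigr)\,dt=\int(u+v)\,dm\le M.
\]
This completes the proof.\qed

\subsection*{Proof of Fact \ref{pencil}}
For a scalar $n\times n$ matrix $C$, let $r(C):=\rk(a\otimes I+b\otimes C)$. This depends only on the similarity class of $C$.

(1) Let $t_1,\dots,t_n$ be distinct and let $t_0$ be arbitrary. The companion matrices $C$ of $\prod_i(x-t_i)$ and $C_0$ of $(x-t_0)^n$ differ in one column only, so $r(C)\ge r(C_0)-1$. The first is diagonalizable, and the second is similar to a Jordan block. Hence $\sum_ir(t_i)\ge nr(t_0)-1$. Taking the supremum over $t_0$ gives $\sum_i(r^*-r(t_i))\le1$, which proves (1).

(2) For $t\ne0$ the matrix $C_t:=\left(\begin{smallmatrix}0&1\\0&t\end{smallmatrix}\right)$ is diagonalizable, so $r(C_t)=r(0)+r(t)\le2\rk a$. By lower semicontinuity the same bound holds at $t=0$. Since $aa^+=1-q_a$ and $a^+a=1-p_a$, we have
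\[
 b-q_abp_a=a(a^+b)+(q_aba^+)a.
\]
One column operation and one row operation now give
\[
 2\rk a\ge\rk\begin{pmatrix}a&b\\0&a\end{pmatrix}=\rk\begin{pmatrix}a&q_abp_a\\0&a\end{pmatrix}=2\rk a+\rk(q_abp_a).
\]
The last equality holds because the three blocks have mutually orthogonal ranges, and so do their adjoints. Hence $q_abp_a=0$.\qed

\end{document}
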